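\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}

\title{Islands of non-Birkhoff orbits in smooth convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stable non-Birkhoff motion in smooth planar billiards with positive curvature. We prove that every such billiard, except the circular one, has an island: a periodic disc in phase space in which contractible invariant circles fill a set of positive area. Every billiard that is not an ellipse has infinitely many islands. No symmetry or genericity is assumed. We also show that, near the boundary, the invariant circles of the islands cover an area that is at least the $(1+\eta)$-th power of the area missed by the essential invariant circles, for any $\eta>0$. These results rest on a dichotomy for twist maps: a nearly integrable map either is integrable or has an island. To single out the ellipses we combine it with the recent solution of the near-boundary Birkhoff conjecture.
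\end{abstract}

\section{Introduction}

A billiard ball in a strictly convex planar table travels along chords and is reflected elastically at the boundary curve $\Gamma$. Its motion is described by an area-preserving twist map $T$ of a cylinder. The best understood orbits of this map are the \emph{Birkhoff} orbits, whose impact points keep their cyclic order under the dynamics. They include periodic orbits of every rational rotation number. They also include the orbits tangent to the caustics that Lazutkin \cite{Laz} constructed near the boundary of any smooth table with positive curvature. In a circle every orbit is Birkhoff. In an ellipse the exceptions are the orbits with a hyperbolic caustic.

Less is known about \emph{non-Birkhoff} orbits in other tables. Boyland and Hall \cite{BH} related non-Birkhoff periodic orbits of twist maps to the absence of invariant circles. Oelen, Rink and Sensi \cite{ORS} constructed such orbits in billiards with a dihedral symmetry, under an inequality between the curvature and the segment length of a symmetric Birkhoff orbit. These results give countably many orbits and do not address stability. In numerical phase portraits, on the other hand, non-Birkhoff motion appears as chains of islands, which are stable and have positive area.

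Islands are usually obtained from a nondegeneracy hypothesis. Dias Carneiro, Oliffson Kamphorst and Pinto de Carvalho \cite{DKP} proved that tables with islands are dense among those with an elliptic orbit of period two, by making a Birkhoff coefficient nonzero; see also \cite{KP}. For general maps, the structure near an elliptic point was established for generic systems by Zehnder \cite{Zeh}. The invariant tori inside resonances were studied, for generic perturbations or under nondegeneracy conditions, by Medvedev, Neishtadt and Treschev \cite{MNT} and by Biasco and Chierchia \cite{BC}. None of this decides whether a given smooth table has an island, and for tables with only a $C^1$ boundary there may be none \cite{Bun}. In this article we answer the question for every smooth table with positive curvature.

To state our results we need some terminology. Write $\T=\R/\Z$. A simple closed curve in a cylinder is \emph{contractible} if it bounds a disc and \emph{essential} otherwise.

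\begin{definition}\label{def:island}
Let $F$ be an area-preserving map. A \emph{KAM circle} is a $C^1$ simple closed curve that is invariant under an iterate of $F$, and on which this iterate is conjugate to an irrational rotation. An \emph{island} is a closed disc $\Delta$ with $F^q(\Delta)=\Delta$ for some $q\ge1$, which contains a nested family of $F^q$-invariant KAM circles such that
\begin{itemize}
\item[i)] the family includes $\partial\Delta$ and covers a set of positive area;
\item[ii)] its members have pairwise distinct rotation numbers.
\end{itemize}
We call these curves the \emph{circles of the island}.
\end{definition}

The phase space of the billiard has coordinates $(x,\varphi)\in\T\times(0,\pi)$, where $x$ is normalized arc length and $\varphi$ is the angle of reflection. All orbits in an island of $T$ share one rational rotation number around the table, which we call the rotation number of the island. The orbits on its circles are non-Birkhoff, and the island contains non-Birkhoff periodic orbits with arbitrarily long minimal periods, see Lemma \ref{lem:nonB}. Our main result is the following classification.

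\begin{theorem}\label{thm:main}
Let $\Gamma$ be a $C^\infty$ simple closed curve with positive curvature.
\begin{itemize}
\item[i)] If $\Gamma$ is a circle, then its billiard has no island.
\item[ii)] If $\Gamma$ is a noncircular ellipse, then its billiard has islands, all of rotation number $\frac12$.
\item[iii)] In all other cases, every neighborhood of $\{\varphi=0\}$ contains the orbit of an island. In particular, there are infinitely many disjoint islands, with distinct rotation numbers tending to zero.
\end{itemize}
\end{theorem}

Parts i) and ii) are classical, and the content of the theorem is part iii). The circle is thus the only smooth table without stable non-Birkhoff motion. For example, every noncircular $\mathbb D_n$-symmetric table of this class with $n\ge3$ has infinitely many islands, whether or not it satisfies the inequality of \cite{ORS}.

Our second result says that the islands are large. Let $\mathcal N(\delta)$ be the area of the set of points with $\varphi<\delta$ that lie on no essential invariant circle. This set contains all non-Birkhoff points with $\varphi<\delta$, and in particular all chaotic motion there.

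\begin{theorem}\label{thm:area}
For $\Gamma$ as in Theorem \ref{thm:main} there is a constant $B$ with the following property. For every $\eta>0$ and all sufficiently small $\delta>0$, the circles of the islands contained in $\{\varphi<B\delta\}$ cover an area of at least
\[
\mathcal N(\delta)^{1+\eta}.
\]
Unless $\Gamma$ is an ellipse, $\mathcal N(\delta)>0$ for all $\delta>0$.
\end{theorem}

Both theorems come from a statement about general twist maps. Put $A_a=\T\times[-a,a]$ and $F_0(\theta,y)=(\theta+y,y)$. A map $F$ is \emph{exact} if the form $F^*(y\,d\theta)-y\,d\theta$ is exact.

\begin{theorem}\label{thm:twist}
For every $0<\eta<1$ there are $R\in\mathbb N$ and $\varepsilon>0$ such that every exact $C^\infty$ embedding $F:A_5\to\T\times\R$ with $\|F-F_0\|_{C^R}\le\varepsilon$ has one of the following two properties.
\begin{itemize}
\item[{\rm I)}] A $C^1$ embedding $\Phi:A_{3/2}\to A_2$ conjugates $F$ to a map $(\theta,y)\mapsto(\theta+\omega(y),y)$, with $\omega$ continuous and strictly increasing. It sends the circles $y=\mathrm{const}$ to graphs, and $A_1$ lies in the interior of its image.
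\item[{\rm II)}] There is a number $0<\sigma<1$ such that $F$ has an island with orbit in $A_3$ whose circles cover an area of at least $\sigma^{1+\eta}$, while $F$-invariant essential KAM circles in $A_2$ cover $A_1$ up to an area of at most $\sigma^{1-\eta}$.
\end{itemize}
\end{theorem}

Nothing is assumed about the perturbation except its size. For a billiard, Theorem \ref{thm:twist} implies that either islands accumulate on the boundary, or a neighborhood of the boundary is foliated by invariant circles. That such a foliation forces an ellipse is the near-boundary Birkhoff conjecture. After the results of \cite{Bia,BM,KS}, among others, it was recently proved in the preprints \cite{O1,O2}. We quote it as Theorem \ref{thm:collar}. It is used only for Theorem \ref{thm:main} iii) and the last sentence of Theorem \ref{thm:area}. Conversely, Theorem \ref{thm:main} shows that the foliation hypothesis in that result can be replaced by the mere absence of islands near the boundary, a condition which a priori allows instability zones.

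To prove Theorem \ref{thm:twist}, we run a KAM iteration on a whole annulus, without removing resonances. The obstructions at each step are the values of the Fourier coefficients of the error on their resonant circles. If all of them are slightly smaller than the error, we absorb them in the next error and continue. If one of them is not, it creates an island. The difficulty is that the resulting pendulum has an arbitrary potential, whose wells may be flat, or isochronous near their bottoms. Lemma \ref{lem:well} finds a region of quantitative twist for every potential, by means of Abel's inversion formula and a positivity argument.

Several ingredients are classical. The obstructions go back to Poincar\'e, and the reduction of a resonance to a pendulum is standard \cite{AKN}. KAM schemes that converge when resonant terms are absent were used by R\"ussmann \cite{Rus}, and resonant terms play a related role in Krikorian's work on normal forms \cite{Kri}. We use Moser's analytic smoothing, as presented in \cite{Sal}.

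The article is arranged in the following way. Section \ref{sec:billiard} collects the facts about billiards that we need, and Section \ref{sec:tools} those about twist maps. Section \ref{sec:well} treats the period function of a potential well. In Section \ref{sec:resonance} we show that a large resonant coefficient creates an island, and in Section \ref{sec:proof} we prove Theorem \ref{thm:twist}. Theorems \ref{thm:main} and \ref{thm:area} are proved in Section \ref{sec:boundary}, which also contains an application to elliptic fixed points. Section \ref{sec:concl} discusses what remains open.

\section{Islands and the Birkhoff property}\label{sec:billiard}

In this section we relate islands to non-Birkhoff orbits, and we quote two theorems on the dynamics near the boundary. Throughout, $\Gamma$ is $C^\infty$ with positive curvature. The billiard map preserves the area form $\sin\varphi\,dx\wedge d\varphi$.

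We lift the impact points of an orbit to a real sequence with $0<x_{i+1}-x_i<1$. The orbit is \emph{Birkhoff} if
\[
x_i\le x_j+l\ \Longrightarrow\ x_{i+k}\le x_{j+k}+l\qquad\text{for all } i,j,k,l\in\Z .
\]
By Birkhoff's graph theorem, an essential invariant circle is a graph over $x$, so all orbits on it are Birkhoff \cite{Gol}.

\begin{lemma}\label{lem:nonB}
All orbits in an island of $T$ have the same rational rotation number. The orbits on its circles are non-Birkhoff. The island contains non-Birkhoff periodic orbits with arbitrarily long minimal periods.
\end{lemma}

\begin{proof}
Let $T^q(\Delta)=\Delta$. The lift of $T^q$ maps a lift of $\Delta$ to its translate by some integer $p$. For every orbit starting in $\Delta$, the sequence $u_k=x_{kq}-kp$ is therefore bounded, and the rotation number is $p/q$.

If the orbit is Birkhoff, then $u_k$ is monotone and hence converges. An orbit of $T^q$ on a KAM circle is dense in it, so the circle would lie in a line $x=\mathrm{const}$. This is impossible.

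Finally, apply the Poincar\'e--Birkhoff theorem between two circles of the island. It gives periodic points of $T^q$ with arbitrarily long minimal periods. If such a point were Birkhoff, then each sequence $k\mapsto x_{i+kq}-kp$ would be monotone and periodic. It would be constant, and the point would be fixed by $T^q$.
\end{proof}

We write $O(J^\infty)$ for a function all of whose derivatives are $O(J^k)$ for every $k$.

\begin{theorem}[Marvizi and Melrose \cite{MM}]\label{thm:MM}
Near $\{\varphi=0\}$ there are area-preserving coordinates $(\theta,J)\in\T\times[0,J_0)$, smooth as functions of $(x,1-\cos\varphi)$ and with $J$ comparable to $\varphi^2$, in which
\[
T(\theta,J)=\big(\theta+J^{1/2}g(J),\,J\big)+O(J^\infty).
\]
Here $g$ is smooth on $[0,J_0)$ and $g(0)\ne0$.
\end{theorem}

These are the action-angle coordinates of the interpolating Hamiltonian of \cite[Section 3]{MM}.

\begin{theorem}[OpenAI \cite{O1,O2}]\label{thm:collar}
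If a one-sided neighborhood of $\{\varphi=0\}$ is continuously foliated by essential closed curves, each invariant under $T$, then $\Gamma$ is an ellipse.
\end{theorem}

\section{Nearly integrable twist maps}\label{sec:tools}

This section contains three elementary lemmas and the version of the KAM theorem that we use. Hamiltonians are functions of $(\theta,y,t)$ of period one in $\theta$ and $t$. Their equations are $\dot\theta=\partial_yH$ and $\dot y=-\partial_\theta H$.

\begin{lemma}\label{lem:susp}
Fix $n\ge2$. If $F$ is exact and $C^\infty$ on $A_5$, and $\kappa=\|F-F_0\|_{C^{n+2}}$ is small, then $F$ coincides on $A_4$ with the time-one map of a Hamiltonian $y^2/2+P$. Here $P$ is $C^\infty$ with compact support, and $\|P\|_{C^n}\le C_n\kappa$.
\end{lemma}

\begin{proof}
The exact map $F_0^{-1}\circ F$ is close to the identity, so it has a generating function $S$ of size $O(\kappa)$. Cut $S$ off outside a neighborhood of $A_4$. The functions $uS$, $0\le u\le1$, generate a Hamiltonian isotopy $G_u$ whose Hamiltonian $W_u$ has $C^n$ norm $O(\kappa)$. Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. With $F_0^t(\theta,y)=(\theta+ty,y)$, the isotopy $F_0^t\circ G_{\beta(t)}$ has Hamiltonian $y^2/2+\beta'(t)W_{\beta(t)}\circ F_0^{-t}$. This extends periodically in $t$.
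\end{proof}

The next lemma turns a small twist into a twist of size one.

\begin{lemma}\label{lem:iter}
Fix $n\ge1$ and let $\kappa$ be small. Let $L(\theta,y)=(\theta+\alpha+\gamma y,y)$ with $\alpha\in\R$ and $0<\gamma\le\kappa$, and suppose that $\|f-L\|_{C^n(A_7)}\le\kappa\gamma$. Put $m=\lceil1/\gamma\rceil$. Then $f^m$ is defined on $A_6$, and the iterates $f,\dots,f^m$ change $y$ by $O(\kappa)$. After a translation of $y$ by at most $\frac12$, we have $\|f^m-F_0\|_{C^n(A_5)}\le C_n\kappa$.
\end{lemma}

\begin{proof}
The maps $L^{\pm i}$ with $i\le m$ have uniformly bounded derivatives. Hence $g_i=L^{-i}\circ f^i$ satisfies $g_{i+1}=(\id+e_i)\circ g_i$, with $\|e_i\|_{C^n}\le C_n\kappa\gamma$. As long as $\|g_i-\id\|_{C^n}\le1$, the chain rule gives $\|g_{i+1}-g_i\|_{C^n}\le C_n\kappa\gamma$. Thus $\|g_i-\id\|_{C^n}\le C_n\kappa$ for all $i\le m$. Finally, $L^m(\theta,y)=(\theta+m\alpha+m\gamma y,y)$ and $|m\gamma-1|\le\kappa$. The constant $m\alpha$, taken modulo one, is removed by translating $y$.
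\end{proof}

\begin{lemma}\label{lem:inv}
Let $f$ be exact, and let $\mathcal C$ be an essential KAM circle invariant under $f^m$. Then $f(\mathcal C)=\mathcal C$.
\end{lemma}

\begin{proof}
By exactness, $f(\mathcal C)$ meets $\mathcal C$. The intersection is closed, and $f^m$ maps it into itself. All orbits on $\mathcal C$ are dense, so $\mathcal C\subset f(\mathcal C)$. A circle contained in a circle is equal to it.
\end{proof}

\begin{theorem}[KAM theorem \cite{Laz,Pos,Bou}]\label{thm:KAM}
There are $r_0\in\mathbb N$ and $c_0,C_0>0$ with the following property. Let $H=h(y)+Q(\theta,y,t)$ be $C^\infty$ on $A_{3/2}\times\T$, with $\|h-y^2/2\|_{C^{r_0}}\le c_0$ and $\|Q\|_{C^{r_0}}\le c_0$. Then the time-one map has a family of disjoint invariant essential KAM circles in $A_{3/2}$, with distinct rotation numbers, which covers $A_{5/4}$ up to an area of at most $C_0\|Q\|_{C^{r_0}}^{1/2}$.
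\end{theorem}

An integrable part of finite smoothness is allowed in \cite{Bou}. The time-periodic statement follows from the autonomous one, applied to the nondegenerate Hamiltonian $\exp(\tau+H)$, where $\tau$ is conjugate to $t$. From now on we fix $r=r_0+2$.

\section{The period function of a potential well}\label{sec:well}

In this section and the next two, $s>0$ is a small parameter. The letter $C$ denotes positive constants that depend only on $r$ and may change from line to line.

We consider the Hamiltonian
\[
\mathcal H(x,Y)=\tfrac12Y^2+V(x),\qquad (x,Y)\in\T\times\R .
\]
The following lemma provides closed orbits with twist, with bounds polynomial in $s$. It makes no assumption on the critical points of $V$.

\begin{lemma}\label{lem:well}
Let $V$ be real on $\R$, of period one, and holomorphic with $|V|\le1$ for $|\mathrm{Im}\,x|<s$. Assume that $\max_\R V-\min_\R V\ge s^6$. Then there is an area-preserving embedding
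\[
\Psi:\T\times[-s^C,s^C]\to\T\times[-3,3]
\]
that maps the circles $J=\mathrm{const}$ to contractible closed orbits of $\mathcal H$. In the coordinates $(\vartheta,J)$ that it defines, the flow is $\dot\vartheta=\nu(J)$, $\dot J=0$, with
\[
|\nu'(0)|\ge s^C,\qquad \|\Psi\|_{C^{r+2}},\ \|\Psi^{-1}\|_{C^{r+2}},\ \|\nu\|_{C^{r+2}}\le s^{-C}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a regular level.} By Cauchy's estimate, $|V''|\le2s^{-2}$ on $\R$. Divide $\T$ into $n=\lceil s^{-9}\rceil$ equal intervals. If one of them contains a point with $|V'|\le s^7$, then $|V'|\le3s^7$ on it, so its image under $V$ has length at most $3s^7/n$. Enlarge each such image by $s^{16}$ on both sides. The total length is at most $3s^7+2ns^{16}\le7s^7<s^6$. Hence there is a level $E_0\in(\min V,\max V)$ with
\begin{equation}\label{eq:regular}
|V'(x)|>s^7\qquad\text{whenever } |V(x)-E_0|\le s^{16}.
\end{equation}

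Choose a component of $\{V<E_0\}$ in $\R$. Let $b_-$ and $b_+$ be the first critical points of $V$ to its left and to its right, and put $E_1=\min\{V(b_-),V(b_+)\}$. Then $E_1>E_0+s^{16}$. For $E_0\le E<E_1$, the component of $\{V<E\}$ containing the chosen one is an interval $(x_-(E),x_+(E))$. Its length $\ell(E)$ is less than one and satisfies
\begin{equation}\label{eq:ell}
\ell'(E)=\frac1{|V'(x_-(E))|}+\frac1{|V'(x_+(E))|}\ \longrightarrow\ \infty\qquad\text{as } E\uparrow E_1 .
\end{equation}
Over this interval lies a contractible closed orbit of energy $E$. Its period
\[
\Pi(E)=\sqrt2\int_{x_-(E)}^{x_+(E)}\frac{dx}{\sqrt{E-V(x)}}
\]
is smooth on $[E_0,E_1)$.

We have $\Pi(E_0)\le2s^{-8}$. Indeed, the set where $E_0-V\ge s^{16}$ contributes at most $\sqrt2\,s^{-8}$. By \eqref{eq:regular}, the rest consists of two intervals at the ends, on which $V$ is monotone. Each contributes at most $2\sqrt2\,s$.

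\emph{Step 2: a level with twist.} Let $I$ be the union of the intervals $(x_-(E),x_+(E))$ over $E<E_1$. For $E<E_0$ define $\Pi(E)\ge0$ by the same integral, taken over $I\cap\{V<E\}$. Since $\int_v^e[(E-v)(e-E)]^{-1/2}\,dE=\pi$, Tonelli's theorem gives Abel's formula
\[
\sqrt2\,\pi\,\ell(e)=\int_{-\infty}^{E_0}\frac{\Pi(E)\,dE}{\sqrt{e-E}}+\int_0^{e-E_0}\frac{\Pi(e-u)\,du}{\sqrt u}\,,\qquad E_0<e<E_1 .
\]
The first integral contains all information on the unknown shape of the well below $E_0$. Because $\Pi\ge0$, it is a non-increasing function of $e$. Differentiating, we obtain
\begin{equation}\label{eq:abel}
\sqrt2\,\pi\,\ell'(e)\le\frac{\Pi(E_0)}{\sqrt{e-E_0}}+\int_0^{e-E_0}\frac{\Pi'(e-u)\,du}{\sqrt u}\,.
\end{equation}

Suppose that $\Pi'\le1$ on $[E_0,e]$. We claim that $\ell'(e)\le s^{-16}$. For $e\le E_0+s^{16}$ this follows from \eqref{eq:regular}. For larger $e$, the right-hand side of \eqref{eq:abel} is at most $2s^{-16}+3$, because $e-E_0\le2$. This proves the claim.

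In view of \eqref{eq:ell}, the inequality $\Pi'\le1$ cannot hold on all of $[E_0,E_1)$. Let $E_*$ be the first level in this interval with $\Pi'(E_*)\ge1$. Then
\[
\ell'\le s^{-16}\ \text{ on }[E_0,E_*],\qquad \Pi(E_*)\le3s^{-8}.
\]

On the orbit $\mathcal O$ of energy $E_*$ we have $|\nabla\mathcal H|\ge s^{16}$. Indeed, where $V\le E_0-s^{16}$ we have $Y^2\ge2s^{16}$. Where $E_0-s^{16}<V\le E_0$ we use \eqref{eq:regular}. At the remaining points $x=x_\pm(e)$, with $E_0\le e\le E_*$, we have $|V'|\ge1/\ell'(e)$. Moreover, $\Pi(E_*)\ge s^2$, because the direction of the velocity turns at a rate of at most $\|D^2\mathcal H\|\le2s^{-2}$ and makes a full turn.

\emph{Step 3: action-angle coordinates.} All derivatives of $\mathcal H$ that we need are bounded by $s^{-C}$ for $|Y|\le3$. Choose at most $s^{-C}$ points $z_i$ on $\mathcal O$, equally spaced in time, with a sufficiently high power of $s$ as spacing. Through each of them draw the gradient line of $\mathcal H$. By the inverse function theorem, the energy and the time elapsed since crossing this line are coordinates on a neighborhood of the arc from $z_i$ to $z_{i+1}$. These charts and their inverses have $C^{r+2}$ norms at most $s^{-C}$, since they only involve the flow over very short times.

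The passage time $t_i(E)$ from one gradient line to the next therefore has $C^{r+2}$ norm at most $s^{-C}$ for $|E-E_*|\le s^C$. The same then holds for $\Pi=\sum_it_i$. In the $i$-th chart, with time coordinate $t$, put
\[
\vartheta=\frac{t_1(E)+\dots+t_{i-1}(E)+t}{\Pi(E)}\,,\qquad J=\int_{E_*}^E\Pi(e)\,de .
\]
These are area-preserving coordinates with the stated bounds. The frequency is $\nu=1/\Pi$, and
$|\nu'(0)|=\Pi'(E_*)/\Pi(E_*)^3\ge s^C$.
\end{proof}

\section{Resonant coefficients and islands}\label{sec:resonance}

We now describe the Hamiltonians that occur in the iteration, and we show that a resonant coefficient above a certain threshold creates an island. Let $K$ be a large integer. The constants $C$ do not depend on $K$, but all statements are made for $s$ small depending on $K$. Put
\[
D(a,s)=\{(\theta,y,t):\ |\mathrm{Im}\,\theta|,\ |\mathrm{Im}\,y|,\ |\mathrm{Im}\,t|<s,\ \ |\mathrm{Re}\,y|<a\}.
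\]

\begin{definition}
Let $\frac74\le a\le2$. A pair $(h(y),Q(\theta,y,t))$ is \emph{normalized} on $D(a,s)$ if both functions are holomorphic there and real for real arguments, and
\[
|h''-1|\le\tfrac14,\qquad |Q|\le s^K .
\]
\end{definition}

We write $Q=\sum_{k,l}Q_{kl}(y)e^{2\pi i(k\theta+lt)}$, so that
\begin{equation}\label{eq:fourier}
|Q_{kl}(y)|\le s^Ke^{-2\pi s(|k|+|l|)}.
\end{equation}
Let $(k,l)\ne(0,0)$. The equation $kh'(y)+l=0$ has at most one real solution $y_{kl}$ with $|y_{kl}|\le a-s/4$. If there is one, we define the \emph{resonant coefficient}
\[
c_{kl}=Q_{kl}(y_{kl}).
\]
Otherwise we put $c_{kl}=0$.

\begin{proposition}\label{prop:island}
There is a constant $C_*$ such that the following holds for $K\ge C_*$. Let $(h,Q)$ be normalized on $D(a,s)$, and assume that
\begin{equation}\label{eq:large}
|c_{kl}|>s^{K+6}\qquad\text{for some }(k,l).
\end{equation}
Let $G$ be a $C^\infty$ function on $A_{a-s/8}\times\T$ with $\|G\|_{C^{r+3}}\le s^{3K/2}$. Then the time-one map $F$ of $h+Q+G$ has an island whose orbit under the flow stays in $A_{a-s/8}$, and whose circles cover an area of at least $s^{K/2+C_*}$.
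\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a pendulum.} By \eqref{eq:fourier} and \eqref{eq:large}, we have $|k|\le s^{-2}$. Write $y_*=y_{kl}$ and $h'(y_*)=-l/k=p/q$ in lowest terms, so that $1\le q\le s^{-2}$. Put $b=h''(y_*)$ and $\delta=(s^K/b)^{1/2}$. Introduce coordinates $(x,Y)$ by
\[
\theta=x+pt/q,\qquad y=y_*+\delta Y,\qquad |Y|\le4 .
\]
Cauchy's estimates and the bound on $G$ give
\begin{align*}
\dot x&=b\delta Y+O(\delta^2s^{-C}),\\
\dot Y&=-\delta^{-1}\partial_\theta Q(x+pt/q,y_*,t)+O(\delta^2s^{-C}),
\end{align*}
with remainders estimated in the $C^{r+1}$ norm in $(x,Y)$.

This vector field has $C^{r+1}$ norm at most $\delta s^{-C}$. Its time-$q$ map is therefore the identity plus its integral over $0\le t\le q$, up to an error $O(\delta^2s^{-C})$ in $C^r$. Orbits starting in $|Y|\le3$ stay in $|Y|\le4$ during this time. Define
\[
V(x)=\frac{s^{-K}}q\int_0^qQ(x+pt/q,y_*,t)\,dt
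=s^{-K}\sum_{k'p+l'q=0}Q_{k'l'}(y_*)\,e^{2\pi ik'x}.
\]
Up to the same error, the integral of the vector field is $bq\delta\,(Y,-V'(x))$. At $t=0$ and $t=q$ we have $\theta=x$ modulo one. It follows that, on $|Y|\le3$,
\begin{equation}\label{eq:pend}
F^q=\psi_{bq\delta}+O(\delta^2s^{-C})\qquad\text{in } C^r,
\end{equation}
where $\psi$ is the flow of $\mathcal H=Y^2/2+V(x)$.

We have $|V|\le1$ for $|\mathrm{Im}\,x|<s$. By \eqref{eq:large}, the $k$-th Fourier coefficient of $V$ exceeds $s^6$ in modulus, so $\max V-\min V\ge s^6$. Thus Lemma \ref{lem:well} applies.

\emph{Step 2: reduction to a standard twist.} In the coordinates of that lemma, \eqref{eq:pend} becomes
\[
F^q(\vartheta,J)=\big(\vartheta+bq\delta\,\nu(J),\,J\big)+O(\delta^2s^{-C}),
\]
on an annulus $|J|\le s^C$, provided $K$ is large. This map is exact. Indeed, the essential curves of the annulus bound discs in $|Y|\le3$, and $F^q$ preserves the areas of these discs.

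Put $J=\pm w\rho$ with $|\rho|\le7$, where $w=s^{C_1}$ and the sign is that of $\nu'(0)$. In the coordinates $(\vartheta,\rho)$,
\[
F^q(\vartheta,\rho)=(\vartheta+\alpha+\gamma\rho,\rho)+e,\qquad \gamma=bq\delta w\,|\nu'(0)| .
\]
The error $e$ comes from the quadratic Taylor remainder of $\nu$ and from \eqref{eq:pend}. Since $|\nu'(0)|\ge s^C$, it satisfies
\[
\gamma^{-1}\|e\|_{C^r}\le ws^{-C}+\delta w^{-2}s^{-C}.
\]
We first choose $C_1$ large and then $K$ large. Then $\gamma\le s$ and $\|e\|_{C^r}\le s\gamma$.

\emph{Step 3: the island.} By Lemma \ref{lem:iter}, an iterate of $F^q$ is $O(s)$-close to $F_0$ in $C^r$, after a translation of $\rho$. Lemma \ref{lem:susp} and Theorem \ref{thm:KAM} give disjoint KAM circles of this iterate, with distinct rotation numbers. They cover an area of at least $2$ in the coordinates $(\vartheta,\rho)$. By Lemma \ref{lem:inv} they are invariant under $F^q$.

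In the original cylinder these circles are contractible and nested. Choose one of them such that those inside it cover an area of at least $1$ in the coordinates $(\vartheta,\rho)$. The disc that it bounds is an island, and its orbit stays in $|y-y_*|\le4\delta$. In the coordinates $(\theta,y)$, its circles cover an area of at least $w\delta\ge s^{K/2+C_1+1}$.
\end{proof}

\section{Integrability or islands}\label{sec:proof}

In this section we prove Theorem \ref{thm:twist}. We begin with the iteration step, which applies whenever Proposition \ref{prop:island} does not.

We use coordinate changes $\Phi(\theta,y,t)=(\Phi^t(\theta,y),t)$ obtained by composing flows of Hamiltonians $\chi(\theta,y,t)$ with $t$ frozen. Such a change \emph{transforms} a Hamiltonian $H$ into $H\circ\Phi+W_\Phi$, where $W_\Phi$ does not depend on $H$. It maps solutions of the new Hamiltonian to solutions of $H$. We use the maximum norm for vectors and the associated norm for matrices.

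\begin{lemma}\label{lem:step}
Let $K\ge10$, and let $(h,Q)$ be normalized on $D(a,s)$. Assume that $|c_{kl}|\le s^{K+6}$ for all $(k,l)\ne(0,0)$. Then there is a real holomorphic coordinate change $\phi:D(a-s,s/4)\to D(a-s/2,s/2)$ that transforms $h+Q$ into $h+Q_{00}+Q_+$, with
\[
|Q_+|\le Cs^{K+1},\qquad |\phi-\id|,\ |D\phi-I|\le Cs^{K-5}.
\]
\end{lemma}

\begin{proof}
Put $D'=D(a-s/2,3s/8)$ and $d_{kl}(y)=kh'(y)+l$. Define
\[
Z=\sum_{(k,l)\ne0}c_{kl}\,e^{2\pi i(k\theta+lt)},\qquad
\chi=\sum_{(k,l)\ne0}\frac{Q_{kl}(y)-c_{kl}}{2\pi i\,d_{kl}(y)}\,e^{2\pi i(k\theta+lt)}.
\]
The geometric mean of the hypothesis and \eqref{eq:fourier} gives $|c_{kl}|\le s^{K+3}e^{-\pi s(|k|+|l|)}$. Hence $|Z|\le Cs^{K+1}$ on $D'$.

We claim that on $D'$ the quotients in $\chi$ are holomorphic, and that
\begin{equation}\label{eq:quot}
\left|\frac{Q_{kl}(y)-c_{kl}}{d_{kl}(y)}\right|\le Cs^{K-1}e^{-2\pi s(|k|+|l|)} .
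\end{equation}
For $k=0$ this is clear, because $|d_{0l}|\ge1$. Let $k\neq0$, and suppose first that $y_{kl}$ exists. The bound on $h''$ gives $|d_{kl}(y)|\ge\frac34|y-y_{kl}|$. The numerator vanishes at $y_{kl}$, and Cauchy's estimate for $Q_{kl}'$ along the segment from $y_{kl}$ to $y$ proves \eqref{eq:quot}.

If $y_{kl}$ does not exist, then $-l/k$ lies outside $h'([-a+s/4,a-s/4])$. Since $|\mathrm{Re}\,h'(y)-h'(\mathrm{Re}\,y)|\le\frac14|\mathrm{Im}\,y|$, we have on $D'$
\[
|h'(y)+l/k|\ge\tfrac34\cdot\tfrac s4-\tfrac14\cdot\tfrac{3s}8=\tfrac{3s}{32}\,.
\]
This proves \eqref{eq:quot} in the remaining case.

Summing, we find $|\chi|\le Cs^{K-3}$ on $D'$. The function $\chi$ is real for real arguments, and
\[
(\partial_t+h'\partial_\theta)\chi=Q-Q_{00}-Z .
\]
Let $\tau$ be conjugate to $t$, and let $\phi_u$ be the flow of $\chi$ in the extended phase space. We take $\phi$ to be the $(\theta,y,t)$-part of $\phi_1$. Cauchy's estimates give the stated bounds for $\phi$. They also show that, for $0\le u\le1$, the image of $D(a-s,s/4)$ stays at distance at least $s/16$ from the boundary of $D'$.

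We have $\{\tau+h,\chi\}=Q_{00}+Z-Q$. Taylor's formula therefore yields
\[
(\tau+h+Q)\circ\phi_1=\tau+h+Q_{00}+Z+\int_0^1\big\{Q+(1-u)(Q_{00}+Z-Q),\chi\big\}\circ\phi_u\,du .
\]
The integral is bounded by $Cs^{K-1}s^{K-4}\le Cs^{K+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
We choose $K$ large depending on $\eta$, and we put $R=2K+2$. Next we choose $s_0$ small, and finally $\varepsilon$. Define
\[
s_j=4^{-j}s_0,\qquad a_0=2,\qquad a_{j+1}=a_j-s_j,\qquad D_j=D(a_j,s_j).
\]
By Lemma \ref{lem:susp}, we may replace $F$ by the time-one map of $H=y^2/2+P$, with $\|P\|_{C^{2K}}=O(\varepsilon)$. This does not change $F$ on $A_4$.

Analytic smoothing \cite[Section 3]{Sal} provides entire functions $P_j$, real for real arguments and periodic in $\theta$ and $t$. For $\varepsilon$ small they satisfy
\begin{equation}\label{eq:smooth}
\begin{aligned}
&|P_0|\le s_0^K\ \text{ for } |\mathrm{Im}(\theta,y,t)|<2s_0,\\
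&|P_{j+1}-P_j|\le s_j^{2K}\ \text{ for } |\mathrm{Im}(\theta,y,t)|<2s_{j+1},\\
&\|P-P_j\|_{C^n}\le s_j^{2K-n}\ \text{ on the real domain, for } n\le r+3 .
\end{aligned}
\end{equation}

\emph{The iteration.} At stage $j$ we have a real holomorphic coordinate change $\Phi_j$ on $D_j$ with
\begin{equation}\label{eq:Phi}
|\Phi_j-\id|,\ |D\Phi_j-I|\le\tfrac18 .
\end{equation}
It transforms $y^2/2+P_j$ into $h_j+Q_j$, where $(h_j,Q_j)$ is normalized on $D_j$. We start with $\Phi_0=\id$, $h_0=y^2/2$ and $Q_0=P_0$. Since $\Phi_j$ is real, \eqref{eq:Phi} shows that it maps $D_j$ into the strip $|\mathrm{Im}(\theta,y,t)|<2s_j$.

If a resonant coefficient of $(h_j,Q_j)$ exceeds $s_j^{K+6}$ in modulus, we stop. Otherwise we apply Lemma \ref{lem:step} and put
\[
\Phi_{j+1}=\Phi_j\circ\phi,\qquad h_{j+1}=h_j+(Q_j)_{00},\qquad Q_{j+1}=Q_++(P_{j+1}-P_j)\circ\Phi_{j+1}.
\]
On $D_{j+1}$, the quantities $|\phi-\id|$, $|D\phi-I|$ and $|h_{j+1}''-h_j''|$ are at most $s_j$. Since $\sum_js_j\le2s_0$, the bounds \eqref{eq:Phi} and $|h''_{j+1}-1|\le\frac14$ hold throughout the iteration. Moreover,
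\[
|Q_{j+1}|\le Cs_j^{K+1}+s_j^{2K}\le s_{j+1}^K .
\]
This completes stage $j+1$.

\emph{The iteration never stops.} We have $|\Phi_{j+1}-\Phi_j|\le Cs_j^{K-5}$ on $D_{j+1}$ and $|h_{j+1}-h_j|\le s_j^K$. By Cauchy's estimates, $\Phi_j\to\Phi_\infty$, $h_j\to h$ and $Q_j\to0$ in $C^2$ on $A_{3/2}\times\T$. Also $P_j\to P$ in $C^2$. Hence $\Phi_\infty$ maps solutions of $h$ to solutions of $H$. We have $h''\ge\frac34$, and $\Phi_\infty$ satisfies \eqref{eq:Phi}. Property I holds with $\Phi=\Phi^0_\infty$ and $\omega=h'$.

\emph{The iteration stops at stage $j$.} Write $s=s_j$. On the real domain, $\Phi_j$ transforms $H$ into
\[
h_j+Q_j+G,\qquad G=(P-P_j)\circ\Phi_j .
\]
By \eqref{eq:smooth} and Cauchy's estimates for $\Phi_j$, we have $\|G\|_{C^{r+3}}\le s^{2K-C}\le s^{3K/2}$ for $|y|\le a_j-s/8$. Proposition \ref{prop:island} gives an island. The area-preserving embedding $\Phi_j^0$ carries it to an island of $F$ with orbit in $A_3$, whose circles cover an area of at least $s^{K/2+C_*}$.

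On $A_{3/2}\times\T$ we also have
\[
\|h_j-y^2/2\|_{C^{r_0}}\le C\sum_{i<j}s_i^{K-r_0}\le c_0,\qquad \|Q_j+G\|_{C^{r_0}}\le s^{K-C}.
\]
By Theorem \ref{thm:KAM}, invariant essential KAM circles cover $A_{5/4}$ up to an area of at most $s^{K/2-C}$. By \eqref{eq:Phi}, their images under $\Phi_j^0$ lie in $A_2$ and cover $A_1$ up to the same area. Property II follows with $\sigma=s^{K/2}$, provided $K\eta/2\ge\max\{C,C_*\}$.
\end{proof}

\section{Billiards with infinitely many islands}\label{sec:boundary}

We now apply Theorem \ref{thm:twist} in thin annuli near the boundary of the phase space. The argument only uses the normal form, so we state it for general maps.

\begin{theorem}\label{thm:end}
Let $F:\T\times(0,J_0)\to\T\times(0,\infty)$ be an area-preserving $C^\infty$ embedding of the form
\[
F(\theta,J)=\big(\theta+\alpha+J^\mu g(J),\,J\big)+O(J^\infty),
\]
where $\mu>0$, the function $g$ is smooth on $[0,J_0)$, and $g(0)\ne0$.
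\begin{itemize}
\item[i)] Either every neighborhood of $\{J=0\}$ contains the orbit of an island, or some neighborhood of $\{J=0\}$ is continuously foliated by invariant essential circles.
\item[ii)] Let $\mathcal N_*$ be the area of the set of points with $J\le J_*$ that lie on no invariant essential circle. For every $\eta>0$ and all sufficiently small $J_*$, the circles of the islands contained in $\{J<2J_*\}$ cover an area of at least $\mathcal N_*^{1+\eta}$.
\end{itemize}
\end{theorem}

\begin{proof}
The integral of the closed form $F^*(J\,d\theta)-J\,d\theta$ over $\{J=c\}$ does not depend on $c$, and it tends to zero with $c$. So $F$ is exact.

Fix $0<\eta'<1$, and let $R$ and $\varepsilon$ be the corresponding constants of Theorem \ref{thm:twist}. For small $c>0$ consider the \emph{window}
\[
J=c\pm c^2y,\qquad |y|\le7,
\]
where the sign is that of $g(0)$. In the coordinates $(\theta,y)$ we have
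\[
F(\theta,y)=(\theta+\alpha'+\gamma y,y)+e,
\]
with $\gamma$ comparable to $c^{\mu+1}$ and $\|e\|_{C^R}=O(c^{\mu+2})$. Lemma \ref{lem:iter} applies with $\kappa=O(c)$. For small $c$, an iterate $F^m$ therefore satisfies the hypothesis of Theorem \ref{thm:twist}, after a translation of $y$ by at most $\frac12$. The translated annulus $A_1$ contains the \emph{core} $|J-c|\le c^2/2$ of the window.

If the window has property II, then the island of $F^m$ is an island of $F$ whose orbit lies in the window. The essential KAM circles are $F$-invariant, by Lemma \ref{lem:inv}. If the window has property I, then the leaves with irrational rotation number are dense, and they are $F$-invariant by the same lemma. By continuity, all leaves are $F$-invariant.

\emph{Proof of i).} If property II occurs for arbitrarily small $c$, then the first alternative holds. Suppose instead that all windows with small $c$ have property I. We claim that their foliations fit together.

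Let $z$ lie in the interior of the foliated annuli of two windows. Choose points $z_n\to z$ on leaves $\mathcal C_n$ of the first foliation that have irrational rotation number. Let $\mathcal C_n'$ be the leaf of the second foliation through $z_n$. The set $\mathcal C_n\cap\mathcal C_n'$ is nonempty, closed and invariant, so $\mathcal C_n=\mathcal C_n'$. In the limit, the two leaves through $z$ coincide. This proves the claim.

A neighborhood of $\{J=0\}$ is thus a disjoint union of invariant graphs $J=u_v(\theta)$, which we label by $v=u_v(0)$. We put $u_0=0$. For each $\theta$, the map $v\mapsto u_v(\theta)$ is strictly increasing and onto an interval, so it is continuous. By Dini's theorem it is jointly continuous in $(\theta,v)$. Hence $(\theta,v)\mapsto(\theta,u_v(\theta))$ is a homeomorphism, and this is the required foliation.

\emph{Proof of ii).} Put $c_1=J_*$ and $c_{i+1}=c_i-c_i^2/2$. The cores of the windows at the points $c_i$ cover $\{0<J\le J_*\}$. The windows lie in $\{J<2J_*\}$, and each point belongs to at most $M$ of them, for an absolute constant $M$. Moreover, $\sum_ic_i^2=2J_*\le1$.

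Let $n_i$ be the area, in the coordinates $(\theta,y)$, of the part of the $i$-th core that lies on no invariant essential circle. Then $\mathcal N_*\le\sum_ic_i^2n_i$. If the window has property I, then $n_i=0$. If it has property II, then it contains an island whose circles cover an area of at least $n_i^\beta$ in these coordinates, where $\beta=(1+\eta')/(1-\eta')$. By Jensen's inequality, the circles of all these islands cover an area of at least
\[
\frac1M\sum_ic_i^2n_i^\beta\ \ge\ \frac1M\Big(\sum_ic_i^2n_i\Big)^\beta\ \ge\ \frac{\mathcal N_*^\beta}M\,.
\]
Choose $\eta'$ so that $\beta<1+\eta$. Since $\mathcal N_*\le J_*$, the last quantity is at least $\mathcal N_*^{1+\eta}$ for small $J_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In a circle all orbits are Birkhoff, so Lemma \ref{lem:nonB} gives i).

In a noncircular ellipse, the only orbits that lie on no essential invariant circle are those with a hyperbolic caustic, together with the minor axis. They have rotation number $\frac12$, and by Lemma \ref{lem:nonB} so does every island. These orbits fill closed analytic curves around the minor axis, on which $T^2$ is conjugate to a rotation. The rotation angle depends analytically on the curve. It is not constant, as it is nonzero at the center and tends to zero at the separatrix. An interval of curves on which it is strictly monotone provides an island. This proves ii).

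Now let $\Gamma$ not be an ellipse. By Theorem \ref{thm:MM}, we can apply Theorem \ref{thm:end} with $\mu=\frac12$. Theorem \ref{thm:collar} excludes the foliation. So every neighborhood of $\{\varphi=0\}$ contains the orbit of an island. An island with orbit in $\{\varphi<\delta\}$ has a positive rotation number of size $O(\delta)$. Infinitely many rotation numbers therefore occur, and islands with distinct rotation numbers are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
Because $J$ is comparable to $\varphi^2$, there are constants $B_1$ and $B$ with
\[
\{\varphi<\delta\}\subset\{J\le B_1\delta^2\},\qquad \{J<2B_1\delta^2\}\subset\{\varphi<B\delta\}
\]
for small $\delta$. The estimate follows from Theorem \ref{thm:end} ii) with $J_*=B_1\delta^2$. If $\Gamma$ is not an ellipse, then $\{\varphi<\delta\}$ contains an island. Its circles consist of non-Birkhoff points and cover a positive area, so $\mathcal N(\delta)>0$.
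\end{proof}

Theorem \ref{thm:end} also applies around an elliptic point, for instance around an elliptic periodic orbit of a billiard.

\begin{corollary}
Let a $C^\infty$ area-preserving map have an elliptic fixed point with irrational rotation number and a nonlinear Birkhoff normal form. Then either a punctured neighborhood of the point is foliated by invariant circles, or every punctured neighborhood contains the orbit of an island that does not surround the point.
\end{corollary}

\begin{proof}
By Borel's lemma, applied to a generating function, there are smooth area-preserving coordinates in which the map agrees with its normal form to infinite order. In symplectic polar coordinates it has the form required in Theorem \ref{thm:end}, with $\mu$ a positive integer.
\end{proof}

\section{Conclusion and discussion}\label{sec:concl}

We have shown that stable non-Birkhoff motion occurs in every smooth billiard with positive curvature except the circle. It occurs at infinitely many rotation numbers in every such billiard except the ellipses. Near the boundary, this motion is nearly as abundant, on a logarithmic scale, as all motion off the essential invariant circles taken together. The mechanism is that a KAM iteration on a full annulus can only fail at a resonance strong enough to carry an island.

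Our theorems leave several questions open. An island contains a periodic point, by Brouwer's theorem, but the well that produces it may have a flat bottom. We therefore do not prove that every noncircular table has a nondegenerate elliptic periodic orbit. We also do not show that the separatrices around the islands split. Positive topological entropy is known for generic analytic tables \cite{BFLS}, but our argument says nothing about it for an individual table. Finally, the rotation numbers of the islands accumulate at zero, but we do not know whether they are dense near zero.

Only Theorems \ref{thm:MM} and \ref{thm:collar} are specific to classical billiards. Theorem \ref{thm:end} applies to any other billiard system with a normal form of the same kind, and yields either a foliated collar or infinitely many islands. To identify the exceptional tables in such a system, one would need a counterpart of Theorem \ref{thm:collar}.

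\end{document}
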